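\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Scattering for NLS outside two convex obstacles]{Scattering for solutions of NLS outside two strictly convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite energy solution of the defocusing non-linear Schr\"odinger equation outside two smooth strictly convex bodies of $\R^3$ scatters in the energy space. The power is any one strictly between the mass critical and the energy critical ones. The domain traps a ray, and no symmetry or smallness is assumed.
\end{abstract}

\maketitle

\section{Introduction and main results.}

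The subject of this paper is the long time behavior of solutions to
\begin{equation}\label{nls}
\left\{\begin{array}{rcl}
i\partial_t u+\Delta u&=&|u|^{p-1}u,\qquad x\in\Omega,\quad 7/3<p<5,\\
u|_{\partial\Omega}&=&0,\\
u(0)&=&u_0\in H^1_0(\Omega),
\end{array}\right.
\end{equation}
where $\Omega=\R^3\setminus(\Theta_+\cup\Theta_-)$. The obstacles $\Theta_\pm$ are disjoint, compact, smooth and strictly convex, meaning that their second fundamental forms are definite. The shortest segment joining them carries a periodic ray of geometrical optics.

In the whole space, scattering is due to Ginibre and Velo \cite{GV}, and the interaction Morawetz inequality of \cite{CKSTT} gives a short proof. Planchon and Vega \cite{PV1} brought that inequality to exterior domains and treated the cubic equation outside a star-shaped obstacle. Higher powers were handled in \cite{IP}, the plane in \cite{PV2}, and almost star-shaped obstacles in \cite{AS}. Outside one strictly convex obstacle the range $7/3<p<5$ is covered in \cite{I}, and $p=5$ in \cite{KVZ}. None of these domains traps a ray.

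For two obstacles the linear theory is well developed, through the work of Ikawa \cite{Ik}, Burq \cite{B} and Lafontaine \cite{L1}. Lafontaine raised the question of large data scattering in this geometry. In \cite{L2} he studied a proxy for it, with two repulsive potentials in place of the obstacles. Lafontaine and Shakarov \cite{LS} allow trapping by a metric, provided that it is damped. Recently Lafontaine and Laurent \cite{LL} proved scattering outside two strictly convex obstacles for the energy critical \emph{wave} equation. To our knowledge the problem for \eqref{nls} has remained open, and we solve it here.

We need some notation. Choose coordinates $x=(x_1,x')\in\R\times\R^2$ in which the closest points of the two obstacles are $z_\pm=\pm Le_1\in\Theta_\pm$. By convexity $\Theta_\pm\subset\{\pm x_1\ge L\}$. Let $n$ be the unit normal to $\partial\Omega$ pointing into $\Omega$. We write $U(t)=e^{it\Delta_\Omega}$ for the linear Dirichlet flow, and
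$$
D=H^2\cap H^1_0(\Omega),\qquad j=2\im(\bar u\nabla u),\qquad \kappa=\frac{p-1}{p+1}.
$$
A solution is \emph{strong} if it belongs to $C(\R;D)\cap C^1(\R;L^2)$. Strong solutions conserve mass and energy, so $\sup_t\|u(t)\|_{H^1}$ is bounded in terms of $\|u_0\|_{H^1}$.

Our starting point is the following form of the bilinear virial identity of \cite{PV1,PV2}.

\begin{theorem}\label{T1}
Let $\rho$ be a smooth, even, convex function on $\R^3$ whose derivatives of orders $1$ to $4$ are bounded. For a strong solution $u$ and $\sigma=\pm1$ set
$$
J_\sigma(t)=\int_{\Omega\times\Omega}\nabla\rho(x+\sigma y)\cdot j(x)\,|u(y)|^2\,dx\,dy .
$$
Then
\begin{multline*}
\frac12\frac{dJ_\sigma}{dt}\ge\kappa\int_{\Omega\times\Omega}\Delta\rho(x+\sigma y)|u(x)|^{p+1}|u(y)|^2dx\,dy\\
+\int_{\partial\Omega\times\Omega}n(x)\cdot\nabla\rho(x+\sigma y)\,|\partial_nu(x)|^2|u(y)|^2dS_x\,dy .
\end{multline*}
\end{theorem}

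The boundary integral has no sign, and it is hardest to control at the ends $z_\pm$ of the trapped ray. The key idea of \cite{PV2} is to add the cases $\sigma=1$ and $\sigma=-1$, so that the boundary terms partly cancel. There the cancellation produces decay in $y$. We use it to produce vanishing in $x$. If $\rho$ depends only on the variables transverse to the ray, the coefficient of $|\partial_nu|^2$ in each boundary term vanishes to first order at $z_\pm$. In the sum it vanishes to second order.

Second order is what one can hope to control with a vector field equal to $x-z_\pm$ on $\Theta_\pm$. The divergence of the field that we use is not constant, and this gives a bilaplacian term without sign. For waves there is a classical remedy, see \cite{MRS}: the equation is used to trade part of that term for $|\partial_tu|^2$. For \eqref{nls} one gets $\re(i\bar u\partial_tu)$ instead, which may be negative.

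Our second ingredient deals with this. The negative part comes from the time frequencies where $i\partial_t+\Delta$ is elliptic. It is therefore bounded by the potential energy, times a constant attached to the Riesz projection in time. For $7/3<p<5$ that constant is small enough to be absorbed.

Let us call a pair $(a,b)$ \emph{good} if
$$
2<a<\infty,\qquad 2\le b\le\infty,\qquad \frac12<\frac2a+\frac3b<\frac32 .
$$
We fix once and for all an exponent $a_0$ with
$$
\max(2,p-1)<a_0<\min(4,2(p-1)).
$$
Here is the main result.

\begin{theorem}\label{T2}
Let $7/3<p<5$ and $u_0\in H^1_0(\Omega)$. Then \eqref{nls} has a unique solution $u\in C(\R;H^1_0)\cap L^{a_0}_{\rm loc}(\R;L^\infty)$. For every good pair, $\|u\|_{L^a(\R;L^b)}$ is bounded in terms of $\|u_0\|_{H^1}$. There are unique $u_\pm\in H^1_0(\Omega)$ such that
$$
\lim_{t\to\pm\infty}\|u(t)-U(t)u_\pm\|_{H^1}=0 .
$$
\end{theorem}

It rests on two a priori estimates, whose proofs use no dispersive information on $U(t)$.

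\begin{theorem}\label{T3}
Let $7/3<p<5$ and $q_0=5(p+3)/2$. Every strong solution satisfies
\begin{equation}\label{bdy}
\sum_\pm\int_\R\int_{\partial\Theta_\pm}|x-z_\pm|^2|\partial_nu|^2\,dS\,dt\le C
\end{equation}
and
\begin{equation}\label{apriori}
\|u\|_{L^{q_0}(\R;L^{10/3})}\le C,
\end{equation}
where $C$ depends only on $p$, $\Omega$ and a bound for $\|u_0\|_{H^1}$.
\end{theorem}

\begin{remark}\upshape
For two balls the field $(0,x')$ points out of the obstacles, which simplifies the geometry a great deal. This property fails in general, for instance for a thin ellipsoid tilted with respect to the ray. Theorem \ref{T2} puts no condition on the shapes or on the relative position.
\end{remark}

\begin{remark}\upshape
The critical powers $p=7/3$ and $p=5$ are not covered, and neither are three or more obstacles.
\end{remark}

All the proofs are in the next section. We begin with Theorems \ref{T1} and \ref{T3}, then collect the linear estimates, and end with Theorem \ref{T2}.

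\section{Proofs.}

Let $Z$ be a bounded Lipschitz vector field and $u$ a strong solution. Then
$$
\frac d{dt}\int_\Omega Z\cdot j=2\im\int_\Omega\partial_t\bar u\,(2Z\cdot\nabla u+u\dv Z).
$$
Inserting the equation and integrating by parts gives the usual virial identity
\begin{multline}\label{virial}
\frac d{dt}\int_\Omega Z\cdot j=4\int_\Omega\partial_kZ_l\re(\partial_k\bar u\,\partial_lu)-\int_\Omega\dv Z\,\Delta|u|^2\\
+2\kappa\int_\Omega\dv Z\,|u|^{p+1}+2\int_{\partial\Omega}Z\cdot n\,|\partial_nu|^2 ,
\end{multline}
with summation over $k,l$. For linear solutions it holds with $\kappa=0$. Both $|u|^2$ and its gradient vanish on $\partial\Omega$, so two derivatives can be moved off $|u|^2$ without boundary terms.

\begin{proof}[Proof of Theorem \ref{T1}]
Apply \eqref{virial} with
$$
Z(t,x)=\int_\Omega\nabla\rho(x+\sigma y)|u(t,y)|^2dy.
$$
Write $H$ for the Hessian of $\rho$ at $x+\sigma y$. Since $\partial_t|u|^2=-\dv j$, the time dependence of $Z$ adds the term $\sigma\iint H(j(x),j(y))$. One integration by parts in each variable gives
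$$
-\iint\Delta^2\rho(x+\sigma y)|u(x)|^2|u(y)|^2=-\sigma\iint H\big(\nabla|u|^2(x),\nabla|u|^2(y)\big).
$$
As $\rho$ is even, $H$ is symmetric in $(x,y)$. These two terms and the first term on the right of \eqref{virial} thus add up to
$$
2\iint H(\Phi,\bar\Phi)\ge0,\qquad \Phi=\bar u(y)\nabla u(x)-\sigma u(x)\nabla\bar u(y).
$$
The remaining terms are those of the statement.
\end{proof}

The proof of Theorem \ref{T3} requires three lemmas. The first one is the cancellation.

\begin{lemma}\label{L1}
Let $\rho(x)=(1+|x'|^2)^{1/2}$. For $x\in\partial\Theta_\pm$ and $y\in\R^3$,
$$
\big|n(x)\cdot\big(\nabla\rho(x+y)+\nabla\rho(x-y)\big)\big|\le C|x-z_\pm|^2 .
$$
\end{lemma}

\begin{proof}
The field $\nabla\rho$ is odd and $1$-Lipschitz, and it does not depend on $x_1$. Hence
$$
|\nabla\rho(x+y)+\nabla\rho(x-y)|=|\nabla\rho(y+x)-\nabla\rho(y-x)|\le2|x'|\le2|x-z_\pm| .
$$
It is also orthogonal to $n(z_\pm)=\mp e_1$. We may therefore replace $n(x)$ by $n(x)-n(z_\pm)$, which is $O(|x-z_\pm|)$.
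\end{proof}

The second one provides the multiplier.

\begin{lemma}\label{L2}
Let $0<\delta<1$. There are $R>0$, a bounded Lipschitz field $Z$ on $\R^3$ and functions $g\in L^\infty$, $h\in W^{2,\infty}$ with the following properties, where $\omega=\min(1,R/|x|)$.
\begin{enumerate}
\item[(i)] $Z=x-z_\pm$ on $\Theta_\pm$.
\item[(ii)] $\dv Z=g+h$, with $0\le g\le(1+\delta)\omega$, $h\ge2\omega$ and $\Delta h\le0$.
\item[(iii)] $2\,\partial_kZ_l\,\xi_k\xi_l\ge g|\xi|^2$ almost everywhere, for all $\xi\in\R^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $R$ so large that $\delta(R-|x|)\ge L$ on both obstacles. Set
$$
\ell=\min\big(L,\delta(R-|x|)_+\big),\qquad\theta=\max\big(-\ell,\min(x_1,\ell)\big).
$$
Then $\theta=\pm L$ on $\Theta_\pm$, and $\theta=0$ for $|x|\ge R$. Almost everywhere $\nabla\theta$ is one of $e_1,\nabla\ell,-\nabla\ell$. It follows that
\begin{equation}\label{theta}
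|\nabla\theta|\le\omega^3,\qquad \partial_1\theta\ge-\delta\omega .
\end{equation}
We define
$$
h=3\omega-\omega^3,\qquad Z=\tfrac12h\,x-\theta e_1,\qquad g=\omega^3-\partial_1\theta .
$$
Since $h=2$ for $|x|\le R$, (i) holds. The function $h$ is $C^1$, and $\Delta h=-6R^3|x|^{-5}$ for $|x|>R$. The Jacobian matrix of $\frac12hx$ is symmetric, with radial eigenvalue $\omega^3$ and double tangential eigenvalue $h/2\ge\omega\ge\omega^3$. Its trace is $h+\omega^3$, so (ii) follows from \eqref{theta}.

Finally, $2\xi_1(\nabla\theta\cdot\xi)\le(\partial_1\theta+|\nabla\theta|)|\xi|^2$. Therefore
$$
2\,\partial_kZ_l\,\xi_k\xi_l\ge(2\omega^3-\partial_1\theta-|\nabla\theta|)|\xi|^2\ge g|\xi|^2 . \qedhere
$$
\end{proof}

The third lemma concerns functions of time. Let $\hat f(\tau)=\int e^{-it\tau}f(t)dt$, and let $P$ be the Fourier multiplier by $\mathbf 1_{\tau>0}$. Thus $i\partial_t\le0$ on the range of $P$. We use the theorem of Hollenbeck and Verbitsky \cite{HV}: on complex valued $L^m(\R)$, $1<m<\infty$, both $P$ and $1-P$ have norm $1/\sin(\pi/m)$.

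\begin{lemma}\label{L3}
For $10/3<m<6$ there is a constant $0\le c_m<2-6/m$ such that
\begin{equation}\label{riesz}
-\re\int_\R|f|^{m-2}f\,\overline{Pf}\,dt\le c_m\int_\R|f|^m dt,\qquad f\in L^m(\R).
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{riesz} for $m=2,4,6$. Clearly $c_2=0$ works. For $m=6$, write $-P=(1-P)-1$ and use H\"older's inequality with $\|1-P\|_{L^6\to L^6}=2$. This gives $c_6=1$.

For $m=4$ we use a classical observation of M.~Riesz. By density assume that $\hat f\in C_0^\infty(\R\setminus\{0\})$. Put $k=Pf$ and $\phi=(f-k)\bar k$. The spectrum of $\phi$ lies in $(-\infty,0)$, so $\int\phi^2=0$. Let $A=\re(f\bar k)$. Then $\re\phi=A-|k|^2$ and $(\im\phi)^2=|f|^2|k|^2-A^2$, whence
$$
\tfrac14|f|^4+|f|^2A+\re(\phi^2)=\big(\tfrac12|f|^2+A-|k|^2\big)^2+A^2\ge0 .
$$
Integrating, we obtain $c_4=1/4$.

Now differentiate $\|e^{-sP}f\|_{L^m}^m$ in $s$. One finds that \eqref{riesz} is equivalent to the bound $\|e^{-sP}\|_{L^m\to L^m}\le e^{c_ms}$ for all $s\ge0$. By the Riesz--Thorin theorem we may then interpolate $c_m$ linearly in $1/m$:
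$$
c_m=\frac12-\frac1m\quad(2\le m\le4),\qquad c_m=\frac52-\frac9m\quad(4\le m\le6).
$$
The first value is less than $2-6/m$ when $m>10/3$, and the second when $m<6$.
\end{proof}

\begin{proposition}\label{P1}
Strong solutions satisfy \eqref{bdy}.
\end{proposition}

\begin{proof}
Let $m=p+1\in(10/3,6)$. Since $2-6/m=2(p-2)/m$, Lemma \ref{L3} allows us to fix $\delta\in(0,1)$ such that
\begin{equation}\label{gap}
\gamma:=\frac{2(p-2-\delta)}{m}>(1+\delta)c_m .
\end{equation}
Take $Z,g,h,\omega$ from Lemma \ref{L2} and put
$$
B(t)=\int_{\partial\Omega}Z\cdot n\,|\partial_nu|^2dS .
$$
By strict convexity $(x-z_\pm)\cdot n(x)\ge c|x-z_\pm|^2$ on $\partial\Theta_\pm$. So $B\ge0$, and it is enough to bound $\int_\R B\,dt$. The constants below do not depend on the time $T$ introduced in Step 1.

\smallskip
\emph{Step 1: the virial identity.} In \eqref{virial} we split $\dv Z=g+h$. We have $-\int h\Delta|u|^2=-\int\Delta h\,|u|^2\ge0$. For the part with $g$ we use the equation, in the form
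$$
-\Delta|u|^2=-2|\nabla u|^2-2|u|^m+2\re(i\bar u\partial_tu).
$$
The term $-2g|\nabla u|^2$ is absorbed thanks to (iii). By (ii),
$$
\kappa(g+h)-g=\kappa h-\frac2mg\ge\gamma\omega.
$$
Hence
\begin{equation}\label{step1}
\frac12\frac d{dt}\int_\Omega Z\cdot j\ge B+\gamma\int_\Omega\omega|u|^m+\int_\Omega g\re(i\bar u\partial_tu).
\end{equation}

Let $\psi(t)$ be smooth, equal to $1$ on $[-T,T]$ and supported in $[-T-1,T+1]$, with $0\le\psi\le1$ and $|\psi'|\le2$. Define
$$
v=\psi u,\qquad w=Pv,\qquad X=\int_{\R\times\Omega}\omega|v|^m<\infty,
$$
where $P$ acts in $t$. Both $v$ and $w$ belong to $L^2(\R;D)\cap H^1(\R;L^2)$. Set also
$$
\nu(x)=\frac1{2\pi}\int_0^\infty\tau|\hat v(\tau,x)|^2d\tau\ge0 .
$$
By Plancherel's theorem, for almost every $x$,
$$
\int_\R\psi^2\re(i\bar u\partial_tu)\,dt=\int_\R\re(i\bar v\partial_tv)\,dt\ge-\nu(x).
$$
Multiply \eqref{step1} by $\psi^2$ and integrate in time. The left side contributes $O(1)$, because $\int Z\cdot j$ is bounded. Using $\psi^2\ge\psi^m$ and $0\le g\le(1+\delta)\omega$ we get
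\begin{equation}\label{first}
\int_{-T}^TB\,dt+\gamma X\le C+(1+\delta)\int_\Omega\omega\nu .
\end{equation}

\smallskip
\emph{Step 2: the elliptic frequencies.} The function $v$ solves
$$
i\partial_tv+\Delta v=|v|^{p-1}v+e,\qquad e=i\psi'u+(\psi-\psi^p)|u|^{p-1}u .
$$
Multiply by $\omega\bar w$, integrate over $\R\times\Omega$ and take real parts. As $P$ is an orthogonal projection, the time derivative gives $-\int\omega\nu$. The Laplacian gives
$$
\re\iint\omega\bar w\Delta w=-\iint\omega|\nabla w|^2-\frac12\iint\nabla\omega\cdot\nabla|w|^2\le0,
$$
because $\omega$ is superharmonic in $\R^3$ and $w$ vanishes on $\partial\Omega$. Applying Lemma \ref{L3} for each fixed $x$, we find
\begin{equation}\label{second}
\int_\Omega\omega\nu\le-\re\iint\omega\big(|v|^{p-1}v+e\big)\bar w\le c_mX+\iint\omega|e||w| .
\end{equation}

\smallskip
\emph{Step 3: the error.} The function $e$ is supported in two time intervals of length one. By H\"older's inequality, the energy bound and the boundedness of $P$ on $L^m(\R)$,
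$$
\iint\omega(\psi-\psi^p)|u|^p|w|\le C\Big(\iint\omega|w|^m\Big)^{1/m}\le CX^{1/m}.
$$
For the other part of $e$, note that $\omega^4\le\omega$ and $\omega^4\in L^1(\R^3)$. At each time,
$$
\|\omega v\|_{L^2}^2\le\|v\|_{L^2}\Big(\int\omega^4|v|^2\Big)^{1/2}\le C\Big(\int\omega|v|^m\Big)^{1/m}.
$$
Thus $\|\omega v\|_{L^{2m}_tL^2_x}\le CX^{1/2m}$. The Riesz projection is bounded on $L^{2m}$ functions with values in a Hilbert space, so $\omega w=P(\omega v)$ obeys the same bound. Hence
$$
\iint\omega|\psi'||u||w|\le CX^{1/2m}.
$$

Inserting these estimates in \eqref{second} and then in \eqref{first}, we arrive at
$$
\int_{-T}^TB\,dt+\big(\gamma-(1+\delta)c_m\big)X\le C\big(1+X^{1/m}+X^{1/2m}\big).
$$
By \eqref{gap} this bounds $X$, and then $\int_{-T}^TB\,dt$, uniformly in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
It remains to prove \eqref{apriori}. Apply Theorem \ref{T1} with the weight of Lemma \ref{L1}, add the cases $\sigma=\pm1$ and integrate in time. We have $|J_\sigma|\le2\|u\|_{L^2}^3\|\nabla u\|_{L^2}$. The sum of the boundary terms is bounded by Lemma \ref{L1}, conservation of mass and Proposition \ref{P1}. Since $\Delta\rho\ge0$, we obtain
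$$
\int_\R\int_{\Omega\times\Omega}\Delta\rho(x-y)|u(x)|^{p+1}|u(y)|^2dx\,dy\,dt\le C .
$$

Extend $u$ by zero, tile $\R^3$ by unit cubes $Q$, and put $\mu(t)=\sup_Q\|u(t)\|_{L^2(Q)}$. We have $\Delta\rho(x-y)\ge c>0$ when $x$ and $y$ lie in the same cube, and $\|u\|_{L^{p+1}(Q)}\ge\|u\|_{L^2(Q)}$. Therefore $\int_\R\mu^{p+3}dt\le C$. Summing the Gagliardo--Nirenberg inequality over the cubes gives
$$
\|u(t)\|_{L^{10/3}}^{10/3}\le C\mu(t)^{4/3}\|u(t)\|_{H^1}^2 .
$$
So $\|u(t)\|_{L^{10/3}}^{5/2}\le C\mu(t)$, and \eqref{apriori} follows.
\end{proof}

We turn to the linear flow. Two known results will be used. Both are global in time, and in both $\chi\in C_0^\infty(\R^3)$ is arbitrary. The first is Burq's smoothing estimate outside two strictly convex obstacles \cite[Section 4]{B}:
\begin{equation}\label{burq}
\|\chi U(t)f\|_{L^2(\R;H^s(\Omega))}\le C\|f\|_{L^2},\qquad0\le s<1/2 .
\end{equation}
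For the second, let $\mathcal O$ be $\R^3$ or the exterior of one smooth compact strictly convex obstacle. If $q>2$ and $2/q+3/r=3/2$, then
\begin{equation}\label{one}
\|\chi e^{it\Delta_{\mathcal O}}f\|_{L^2(\R;H^{1/2})}+\|e^{it\Delta_{\mathcal O}}f\|_{L^q(\R;L^r)}\le C\|f\|_{L^2}.
\end{equation}
This is classical in $\R^3$. With an obstacle, the first bound is in \cite{BGT} and the second in \cite{I}. We glue these estimates by the method of \cite{ST,BGT}. The Strichartz estimates without loss of \cite{L1} will not be needed.

\begin{proposition}\label{P2}
Let $(a,b)$ be a good pair. Then
\begin{equation}\label{hom}
\|U(t)f\|_{L^a(\R;L^b)}\le C\|f\|_{H^1},\qquad f\in H^1_0 .
\end{equation}
Let moreover $2<q<\infty$, and set
$$
\frac1{r_1}=\frac12+\frac2{3q},\qquad\frac1{r_2}=\frac12+\frac1{6q},\qquad N(I)=L^{q'}\big(I;W^{1,r_1}\cap W^{1,r_2}\big).
$$
If $I=[t_0,t_1]$ and $F\in L^1(I;H^1_0)\cap N(I)$, then, with $C$ independent of $I$,
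\begin{equation}\label{inhom}
\Big\|\int_IU(-s)F(s)ds\Big\|_{H^1}+\Big\|\int_{t_0}^tU(t-s)F(s)ds\Big\|_{L^a(I;L^b)}\le C\|F\|_{N(I)} .
\end{equation}
\end{proposition}

\begin{proof}
Write $u=U(t)f$. Apply \eqref{burq} to $f$ and to $\Delta f$. By local elliptic regularity, $f\mapsto\chi u$ maps $D$ to $L^2H^{s+2}$. Interpolating with \eqref{burq},
\begin{equation}\label{level1}
\|\chi u\|_{L^2H^{s+1}}\le C\|f\|_{H^1},\qquad0\le s<1/2 .
\end{equation}

\smallskip
\emph{Step 1: gluing.} Let $\mathcal O$ be $\R^3$ or $\R^3\setminus\Theta_\pm$, and $\Lambda=(1-\Delta_{\mathcal O})^{1/2}$. Let $\chi\in C_0^\infty(\mathcal O)$. By duality in \eqref{one}, the map
$$
G\mapsto\int_\R e^{-it\Delta_{\mathcal O}}\chi G(t)\,dt
$$
is bounded from $L^2H^{-1/2}$ to $L^2$. Applying this to $(1-\Delta)(\chi G)$, we see that it is also bounded from $L^2H^{3/2}$ to the domain of $\Lambda^2$. By interpolation it maps $L^2H^{\lambda-1/2}$ to the domain of $\Lambda^\lambda$ for $0\le\lambda\le2$.

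Now let $\zeta$ be smooth with $\nabla\zeta\in C_0^\infty(\Omega)$, and assume that $\zeta$ vanishes near each obstacle contained in $\mathcal O$. Then $\zeta u$ solves the Schr\"odinger equation in $\mathcal O$ with source $[\Delta,\zeta]u$. Duhamel's formula, \eqref{one} and the Christ--Kiselev lemma \cite{CK} yield
\begin{equation}\label{glue}
\|\Lambda^\lambda(\zeta u)\|_{L^qL^r}\le C\|f\|_{H^1}+C\|\chi u\|_{L^2H^{\lambda+1/2}},\qquad0\le\lambda\le1 .
\end{equation}
Here $(q,r)$ is any pair as in \eqref{one}, and $\chi\in C_0^\infty(\Omega)$ equals $1$ near the support of $\nabla\zeta$.

Given a good pair $(a,b)$, define $r$ by $2/a+3/r=3/2$. Then $0<3/r-3/b<1$, and we choose $\lambda\in(3/r-3/b,1)$. The Dirichlet heat kernel is dominated by the free one. So the kernel of $\Lambda^{-\lambda}$ is dominated by the Bessel kernel, and $\Lambda^{-\lambda}$ maps $L^r$ to $L^b$. As $\lambda<1$, \eqref{glue} and \eqref{level1} give $\|\zeta u\|_{L^aL^b}\le C\|f\|_{H^1}$. A partition of unity by three such functions $\zeta$ proves \eqref{hom}.

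\smallskip
\emph{Step 2: no loss far from the obstacles.} Let the obstacles lie in $\{|x|<R\}$. Take $Z=\varphi(|x|)x/|x|$ with $\varphi$ smooth, zero on $[0,R]$, constant on $[4R,\infty)$, and $\varphi'>0$ in between. Then $\Delta\dv Z$ has compact support, and $\nabla Z$ is nonnegative everywhere and positive definite in $\mathcal A=\{R<|x|<4R\}$. The linear version of \eqref{virial}, together with \eqref{burq}, shows that for $\chi\in C_0^\infty(\mathcal A)$ and $f\in D$,
$$
\|\chi u\|_{L^2H^1}^2\le C\|f\|_{L^2}\|f\|_{H^1}.
$$

Decompose $f=\sum f_M$ over dyadic $M\ge1$, where $f_M$ is the spectral projection of $f$ on $M\le(1-\Delta_\Omega)^{1/2}<2M$. Apply the last bound to $f_M$ and $\Delta f_M$, and use interior elliptic regularity. This gives
$$
\|\chi U(t)f_M\|_{L^2H^k}\le CM^{k-1/2}\|f_M\|_{L^2},\qquad k=1,3 .
$$
The Littlewood--Paley piece of $\chi U(t)f_M$ at Euclidean frequency $K\ge1$ is thus bounded in $L^2H^{3/2}$ by
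$$
C\min\big((K/M)^{1/2},(M/K)^{3/2}\big)\,M\|f_M\|_{L^2}.
$$
By Schur's test $\|\chi u\|_{L^2H^{3/2}}\le C\|f\|_{H^1}$.

We may now take $\lambda=1$ and $\mathcal O=\R^3$ in \eqref{glue}, with $\zeta=0$ for $|x|\le2R$ and $\zeta=1$ for $|x|\ge3R$. Since $2/q+3/r_1'=3/2$,
\begin{equation}\label{far}
\|u\|_{L^qW^{1,r_1'}(|x|>3R)}\le C\|f\|_{H^1}.
\end{equation}

\smallskip
\emph{Step 3: duality.} By \eqref{level1} with $s=1/4$ and Sobolev embedding, $\chi u\in L^2W^{1,12/5}$. Interpolating with $L^\infty H^1$,
\begin{equation}\label{near}
\|u\|_{L^qW^{1,r_2'}(\Omega\cap\{|x|<3R\})}\le C\|f\|_{H^1}.
\end{equation}
The group $U(t)$ is unitary on $H^1_0$. Hence \eqref{far}, \eqref{near} and H\"older's inequality give
$$
\Big|\Big\langle\int_IU(-s)F\,ds,f\Big\rangle_{H^1}\Big|=\Big|\int_I\langle F(s),u(s)\rangle_{H^1}ds\Big|\le C\|F\|_{N(I)}\|f\|_{H^1}.
$$
This bounds the first term in \eqref{inhom}. The bound for the second follows from it, \eqref{hom} and the Christ--Kiselev lemma, because $q'<2<a$.
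\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Put $F(u)=|u|^{p-1}u$. We start with the Cauchy theory. The pair $(a_0,\infty)$ is good, and $p-1<a_0$. Since $p>2$, the function $F$ is $C^2$. Using $\|\nabla u\|_{L^4}^2\le C\|u\|_{L^\infty}\|u\|_{H^2}$ we have
$$
\|F(u)\|_{H^k}\le C\|u\|_{L^\infty}^{p-1}\|u\|_{H^k},\qquad k=1,2 ,
$$
and also
$$
\|F(u)-F(\tilde u)\|_{L^2}\le C\big(\|u\|_{L^\infty}+\|\tilde u\|_{L^\infty}\big)^{p-1}\|u-\tilde u\|_{L^2}.
$$
By \eqref{hom}, the Duhamel map is therefore a contraction, for the $L^\infty_TL^2$ distance, on a ball of $L^\infty_TH^1_0\cap L^{a_0}_TL^\infty$. The time $T$ depends only on $\|u_0\|_{H^1}$. If $u_0\in D$, the map also preserves a ball of $L^\infty_TD$, and the solution lies in $C_TD\cap C^1_TL^2$. Gronwall's lemma gives uniqueness and Lipschitz dependence in $L^2$.

Data in $D$ thus yield global strong solutions. Approximate a general $u_0$ in $H^1_0$ by such data. The corresponding solutions are bounded in $L^\infty H^1$ and in $L^{a_0}_{\rm loc}L^\infty$, and they converge in $L^2$ locally uniformly in time. Their limit $u$ is a global solution with $F(u)\in L^1_{\rm loc}H^1_0$, so $u\in C(\R;H^1_0)$. It inherits the uniform $H^1$ bound and \eqref{apriori}.

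Next we prove the global bounds. Define $q$ by $q'=a_0/(p-1)$; our choice of $a_0$ ensures that $2<q<\infty$. Let $b_1=\frac32q(p-1)$ and $b_2=6q(p-1)$. By H\"older's inequality and the uniform $H^1$ bound,
\begin{equation}\label{nl}
\|F(u)\|_{N(I)}\le C\sum_{k=1,2}\|u\|_{L^{a_0}(I;L^{b_k})}^{p-1}.
\end{equation}
Both pairs $(a_0,b_k)$ are good, since
$$
\frac12<\frac2{a_0}<\frac2{a_0}+\frac3{b_2}<\frac2{a_0}+\frac3{b_1}=\frac2{p-1}<\frac32 .
$$
The $b_k$ are finite, so for $\vartheta>0$ small the pairs $(\alpha,\beta_k)$ defined by
$$
\frac1{a_0}=\frac\vartheta{q_0}+\frac{1-\vartheta}\alpha,\qquad\frac1{b_k}=\frac{3\vartheta}{10}+\frac{1-\vartheta}{\beta_k}
$$
are good as well.

For a compact interval $I$ let $S(I)=\sum_k\|u\|_{L^\alpha(I;L^{\beta_k})}$. It is finite by \eqref{hom}, and it depends continuously on the endpoints of $I$. Suppose that $\|u\|_{L^{q_0}(I;L^{10/3})}\le\eta$. Then Proposition \ref{P2}, \eqref{nl} and H\"older's inequality give
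$$
S(I)\le C_0+C_0\big(\eta^\vartheta S(I)^{1-\vartheta}\big)^{p-1},
$$
where $C_0$ depends only on $p$, $\Omega$ and $\|u_0\|_{H^1}$. If $\eta$ is small in terms of $C_0$, a continuity argument shows that $S(I)\le2C_0$.

By \eqref{apriori}, the real line splits into a bounded number of intervals on which $\|u\|_{L^{q_0}L^{10/3}}\le\eta$. Hence $S(\R)\le C$, and \eqref{nl} gives $\|F(u)\|_{N(\R)}\le C$. Proposition \ref{P2} then bounds $\|u\|_{L^a(\R;L^b)}$ for every good pair.

Finally, by \eqref{inhom},
$$
\|U(-t_1)u(t_1)-U(-t_0)u(t_0)\|_{H^1}\le C\|F(u)\|_{N([t_0,t_1])}.
$$
As $q'<\infty$, the right side tends to $0$ when $t_0$ and $t_1$ both go to $+\infty$, or both to $-\infty$. So $U(-t)u(t)$ has limits $u_\pm$ in $H^1_0$, which completes the proof.
\end{proof}

\begin{remark}\upshape
The range of $p$ enters Theorem \ref{T3} only through \eqref{gap}, where the non-linear term of the virial identity pays for the elliptic time frequencies. The defocusing sign is thus used for more than its positivity: the size of that term matters. The argument says nothing about the focusing equation.
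\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} F. Abou Shakra, \emph{On 2D NLS on non-trapping exterior domains}, arXiv:1304.7628.

\bibitem{B} N. Burq, \emph{Smoothing effect for Schr\"odinger boundary value problems}, Duke Math. J. 123 (2004), 403--427.

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{On nonlinear Schr\"odinger equations in exterior domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 295--318.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004), 987--1014.

\bibitem{GV} J. Ginibre and G. Velo, \emph{Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations}, J. Math. Pures Appl. 64 (1985), 363--401.

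\bibitem{HV} B. Hollenbeck and I. E. Verbitsky, \emph{Best constants for the Riesz projection}, J. Funct. Anal. 175 (2000), 370--392.

\bibitem{Ik} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988), 113--146.

\bibitem{I} O. Ivanovici, \emph{On the Schr\"odinger equation outside strictly convex obstacles}, Anal. PDE 3 (2010), 261--293.

\bibitem{IP} O. Ivanovici and F. Planchon, \emph{On the energy critical Schr\"odinger equation in 3D non-trapping domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 1153--1177.

\bibitem{KVZ} R. Killip, M. Visan and X. Zhang, \emph{Quintic NLS in the exterior of a strictly convex obstacle}, Amer. J. Math. 138 (2016), 1193--1346.

\bibitem{L1} D. Lafontaine, \emph{Strichartz estimates without loss outside two strictly convex obstacles}, arXiv:1709.03836.

\bibitem{L2} D. Lafontaine, \emph{Scattering for NLS with a sum of two repulsive potentials}, arXiv:1812.04968.

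\bibitem{LL} D. Lafontaine and C. Laurent, \emph{On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles}, arXiv:2604.15947.

\bibitem{LS} D. Lafontaine and B. Shakarov, \emph{Scattering for defocusing cubic NLS under locally damped strong trapping}, arXiv:2502.06306.

\bibitem{MRS} C. S. Morawetz, J. V. Ralston and W. A. Strauss, \emph{Decay of solutions of the wave equation outside nontrapping obstacles}, Comm. Pure Appl. Math. 30 (1977), 447--508.

\bibitem{PV1} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

\bibitem{PV2} F. Planchon and L. Vega, \emph{Scattering for solutions of NLS in the exterior of a 2d star-shaped obstacle}, arXiv:1111.0277.

\bibitem{ST} G. Staffilani and D. Tataru, \emph{Strichartz estimates for a Schr\"odinger operator with nonsmooth coefficients}, Comm. Partial Differential Equations 27 (2002), 1337--1372.

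\end{thebibliography}

\end{document}
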